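# Rigid Algebras and Bordisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the free symmetric monoidal $(\infty,2)$-category on a rigid $\mathbb E_n$-algebra, for every $n\ge1$. Its objects are disjoint unions of $n$-discs, its morphisms are framed $(n+1)$-dimensional 1-handlebodies, and its 2-morphisms are framed embeddings. We deduce this from a universal property of the $(\infty,2)$-category of open bordisms and embeddings, parallel to the universal property of cospans. We also show that the factorization homology of an $\mathbb E_n$-algebra extends to all framed $(n+1)$-dimensional bordisms of finite type, and all their embeddings, exactly when the algebra is rigid. The extension is then unique.

## 1 Introduction

The words *category* and *2-category* mean $(\infty,1)$-category and $(\infty,2)$-category. The classical notions are called *ordinary*. An integer $n\ge1$ is fixed throughout.

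### 1.1 Overview

#### Rigid algebras

The existence of duals in a monoidal category can be expressed through the adjoints of its unit and multiplication. Gaitsgory and Rozenblyum [GR17] used this to define rigid presentable categories, and Neuhauser [Neu25] carried the definition to any symmetric monoidal 2-category $\mathcal U$.

**Definition 1.1.** An algebra $A$ in $\mathcal U$ is *rigid* if its unit has a right adjoint in $\mathcal U$ and its multiplication has a right adjoint in $A$-bimodules. An $\mathbb E_n$-algebra is *rigid* if its underlying algebra is.

For example, presheaves on an $\mathbb E_n$-monoidal category with left and right duals form a rigid $\mathbb E_n$-algebra in $\mathrm{Pr}^L$. The case $n=2$ covers the braided tensor categories of quantum topology.

Neuhauser proved that rigid *commutative* algebras are governed by cospans: under a hypothesis on bar constructions, taking rigid commutative algebras is right adjoint to the cospan construction. His proof uses that relative tensor products of commutative algebras are pushouts, and that cospans have a universal property phrased in terms of pushouts. Neither fact is available for $\mathbb E_n$-algebras. Ramzi [Ram26, Introduction] has suggested looking for an $\mathbb E_n$ version of this work. We give one, keeping the ambient 2-category symmetric monoidal.

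#### Bordisms and embeddings

The replacement for cospans is a 2-category $\mathrm{Bord}$. Its objects are $n$-manifolds and its morphisms are framed $(n+1)$-dimensional bordisms, all of finite type but not necessarily compact. Its 2-morphisms are framed *embeddings* that fix the boundary. Let $\mathrm{Bord}^\circ$ be the part in which no object or morphism has a compact component.

Let $\mathrm{Mfld}$ be the category of framed $n$-manifolds of finite type without compact components, and framed embeddings. There is a functor $j\colon\mathrm{Mfld}\to\mathrm{Bord}^\circ$. It sends an embedding $M\subseteq N$ to the cylinder on $N$ with its incoming boundary cut down to $M$.

**Theorem A** (Theorem 4.4). *For every symmetric monoidal 2-category $\mathcal U$, restriction along $j$ identifies the space of symmetric monoidal functors $\mathrm{Bord}^\circ\to\mathcal U$ with the space of symmetric monoidal functors $F\colon \mathrm{Mfld}\to\mathcal U$ such that:*

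1. *$F$ sends every embedding to a left adjoint, and*
2. *for every open cover $M=U\cup V$ with $M,U,V,U\cap V\in \mathrm{Mfld}$, the image of the square of inclusions satisfies the Beck–Chevalley condition.*

Thus the $(n+1)$-dimensional manifolds, together with the homotopy types of their embedding spaces, arise from the $n$-dimensional ones by adjoining adjoints.

#### Handlebodies

Let $\mathrm{Hbdy}\subseteq\mathrm{Bord}^\circ$ consist of the disjoint unions of discs, the 1-handlebodies between them, and all framed embeddings of these handlebodies.

**Theorem B** (Theorem 5.9). *The disc $\mathbb R^n$ is a rigid $\mathbb E_n$-algebra in $\mathrm{Hbdy}$. For every symmetric monoidal 2-category $\mathcal U$, evaluation on it is an equivalence*
$$\mathrm{Map}^\otimes(\mathrm{Hbdy},\mathcal U)\xrightarrow{\ \sim\ }\mathrm{Alg}^{\mathrm{rig}}_{\mathbb E_n}(\mathcal U)^\simeq .$$

No colimits are required of $\mathcal U$. The theorem describes all the operations carried by a rigid $\mathbb E_n$-algebra and all the higher relations among them. For $n=2$, the spaces of 2-morphisms include spaces of framed links in a ball.

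There are earlier results in which surfaces, handlebodies or graphs classify Frobenius-like structures; see [Gia11, Ste25, BZ26]. In those, the Frobenius structure is extra data and all higher morphisms are invertible. Another close relative is the 1-dimensional tangle hypothesis of Ayala and Francis [AF24]. It describes one free $\mathbb E_n$-monoidal category with duals, whereas Theorem B describes the 2-category that contains the universal rigid algebra.

#### Field theories

When $\mathcal U$ has enough colimits, we can treat all manifolds, including closed ones. Call $Z\colon\mathrm{Bord}\to\mathcal U$ *excisive* if its values on $n$-manifolds are given by factorization homology, that is, left Kan extended from discs.

**Theorem C** (Theorem 6.6). *Let $\mathcal U$ be a linear 2-category in the sense of Definition 5.1, for example $\mathrm{Pr}^L_{\mathcal V}$ for a presentably symmetric monoidal $\mathcal V$. Evaluation on $\mathbb R^n$ is an equivalence between the space of excisive symmetric monoidal functors $\mathrm{Bord}\to\mathcal U$ and the space of rigid $\mathbb E_n$-algebras in $\mathcal U$.*

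Restricting to compact bordisms, a rigid $\mathbb E_n$-algebra $A$ gives a framed $(n+1)$-dimensional field theory whose value on a framed $n$-manifold $M$ is $\int_MA$. Such a theory is predicted by the cobordism hypothesis [Lur09] together with the dualizability results of [BJS21, BV26, SSS26]. We use none of these. Functoriality in embeddings is the feature familiar from skein theory and blob homology [MW12], and for $n=2$ the result has the form expected of a derived skein theory; compare [Bai26]. We do not compare it with classical skein modules here.

### 1.2 Organization

In Section 2 we set up the 2-category of bordisms and the functor $j$.

In Section 3 we study *step domains*, which are bordisms immersed in $\mathbb R^n\times[0,1]$ whose slices change only finitely many times. A step domain is the same as a zigzag of immersed $n$-manifolds. Zigzags describe freely added adjoints, an idea due to Dawson, Paré and Pronk [DPP03] and developed for higher categories in [RR25]. The main result of the section is that the Beck–Chevalley condition forces invariance under all isotopy equivalences of step domains.

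In Section 4 we use the h-principle for open manifolds to show that bordisms are a localization of step domains. Theorem A then follows by the Yoneda argument used for spans in [Mac22, CLL25].

In Section 5 we show that factorization homology of a rigid algebra satisfies the hypotheses of Theorem A, and deduce Theorem B. In Section 6 we add the closed manifolds and prove Theorem C.

### 1.3 Notations

- We write $I=[0,1]$. The last coordinate $t$ of $\mathbb R^n\times I$ is called *vertical*, and the others *horizontal*.
- The hom-categories of a 2-category are $\mathcal U(X,Y)$, and $f^R$ is the right adjoint of $f$.
- The space of functors is $\mathrm{Map}$, and that of symmetric monoidal functors is $\mathrm{Map}^\otimes$. The maximal subgroupoid of $\mathcal C$ is $\mathcal C^\simeq$.
- A *bifibration* is a functor that is both a cartesian and a cocartesian fibration. Its transport functors are $f_!\dashv f^*$.
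- Manifolds are smooth, Hausdorff and second countable, and embeddings have codimension zero. A manifold is *open* if it has no compact component.

## 2 Bordisms and embeddings

In this section we define $\mathrm{Bord}$ and $j$, and check that $j$ satisfies the two conditions of Theorem A.

### 2.1 The 2-category of bordisms

A *bordism* is an $(n+1)$-manifold $W$ with a decomposition $\partial W=\partial_0W\sqcup\partial_1W$ into incoming and outgoing parts. Embeddings of bordisms take $\partial_i$ into $\partial_i$. An embedding is an *isotopy equivalence* if it is invertible up to isotopy.

**Definition 2.1.** A *compact region* in $W$ is a subset $K=\{g\ge0\}$, where $g$ is smooth, $g\le-1$ outside a compact set, and $0$ is a regular value of $g$ and of $g|_{\partial W}$. We put $\mathring K=\{g>0\}$ and call $\{g=0\}$ the *free boundary*. The region is a *core* if $\mathring K\to W$ is an isotopy equivalence, and $W$ is *finitary* if it has a core. The same definitions apply to $n$-manifolds without boundary.

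We use three standard consequences of the isotopy extension theorem:

- Every compact subset of a finitary manifold lies in the interior of a core.
- Spaces of embeddings out of a finitary manifold can be computed on a core.
- An isotopy equivalence remains one after deleting finitely many interior points and their images.

Finitary bordisms are closed under deleting such points, under shrinking the boundary to a finitary open subset, and under gluing. In each case one performs the operation on cores and adjusts the corners.

Krannich and Kupers [KK24, §3] construct a symmetric monoidal double category, that is, a Segal object $\mathbb B_\bullet$ in symmetric monoidal categories. Here $\mathbb B_0$ is the category of $n$-manifolds without boundary and spaces of embeddings, and $\mathbb B_1$ is the category of bordisms and spaces of embeddings. Composition is gluing, the units are cylinders, and the tensor product is disjoint union. We suppress collars, which are a contractible choice.

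We restrict to finitary manifolds and add framings. A bordism carries a framing of $TW$, and an object carries an *$(n+1)$-framing*, meaning a framing of $TM\oplus\mathbb R$. This replaces each $\mathbb B_k$ by the right fibration classified by the space of framings. Framings restrict and glue, so we again obtain a symmetric monoidal double category, still denoted $\mathbb B_\bullet$.

**Definition 2.2.** The 2-category $\mathrm{Bord}$ is the one underlying $\mathbb B_\bullet$, so that $\mathrm{Bord}(M,N)$ is the fiber of $\mathbb B_1\to\mathbb B_0\times\mathbb B_0$ over $(M,N)$. The open manifolds and open bordisms span a locally full sub-2-category $\mathrm{Bord}^\circ$.

We write $\mathrm{Mfld}$ for the category of open finitary $n$-manifolds with a framing of $TM$. Its full subcategory of finite disjoint unions of $\mathbb R^n$ is $\mathrm{Disk}$. Symmetric monoidal functors out of $\mathrm{Disk}$ are $\mathbb E_n$-algebras.

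An $(n+1)$-framing of $M$ determines a map $M\to S^n$, and it comes from a framing of $TM$ if this map is nullhomotopic. An open $n$-manifold has homotopy dimension less than $n$. Hence every open object of $\mathbb B_0$ comes from $\mathrm{Mfld}$.

Given a finitary open subset $M\subseteq\partial_0W$, put $W|_M=W\setminus(\partial_0W\setminus M)$. An embedding into $W$ lands in $W|_M$ exactly when its incoming boundary lands in $M$. Restriction to the boundary is a fibration on spaces of embeddings of a core. So $W|_M\to W$ is a cartesian arrow for $\mathbb B_1\to\mathbb B_0\times\mathbb B_0$.

**Construction 2.3.** Restricting the incoming boundary commutes with gluing along the outgoing one. The cartesian fibrations $\mathbb B_{1+k}\to\mathbb B_0$ given by the first vertex therefore straighten to a functor
$$H\colon\mathbb B_0^{\mathrm{op}}\times\mathrm{Bord}\to\mathrm{Cat},\qquad H(M,N)=\mathrm{Bord}(M,N).$$
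Each $H(M,-)$ is corepresentable, with the cylinder on $M$ as universal element. The Yoneda lemma gives a functor $j\colon\mathbb B_0\to\mathrm{Bord}$ with $\mathrm{Bord}(j-,-)\simeq H$. This construction is natural for maps that preserve restrictions and cylinders. Disjoint union is such a map, so $j$ is symmetric monoidal. We also write $j$ for the induced functor $\mathrm{Mfld}\to\mathrm{Bord}^\circ$, which is essentially surjective.

For an embedding $f\colon M\subseteq N$ we get $j(f)=(N\times I)|_M$.

### 2.2 Cobase change

**Definition 2.4.** A *Mayer–Vietoris square* is a square of inclusions
$$\begin{array}{ccc}U\cap V&\xrightarrow{\ a\ }&U\\ {\scriptstyle b}\downarrow&&\downarrow{\scriptstyle u}\\ V&\xrightarrow{\ v\ }&M\end{array}$$
of finitary manifolds with $M=U\cup V$. A functor $F$ from $\mathrm{Mfld}$ or $\mathbb B_0$ to a 2-category satisfies *cobase change* if it sends every morphism to a left adjoint and, for every such square, the Beck–Chevalley 2-morphism $F(b)F(a)^R\Rightarrow F(v)^RF(u)$ is invertible.

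The roles of $U$ and $V$ can be exchanged, so both Beck–Chevalley 2-morphisms of the square are then invertible.

**Lemma 2.5.** *The functor $j$ satisfies cobase change.*

*Proof.* The right adjoint of $j(M\subseteq N)$ is its mirror image. The unit includes $M\times[0,2]$ into $N\times[0,2]$ with both ends restricted to $M$. The counit includes $(N\times[0,2])\setminus((N\setminus M)\times\{1\})$ into $N\times[0,2]$. The two triangle composites are the unit constraints of the double category.

For a Mayer–Vietoris square, put $A=M\setminus U$ and $B=M\setminus V$. The Beck–Chevalley 2-morphism is the inclusion
$$(M\times[0,2])\setminus\big(A\times[0,1]\cup B\times[1,2]\big)\ \subseteq\ (M\times[0,2])\setminus\big(A\times\{0\}\cup B\times\{2\}\big).$$
The closed sets $A$ and $B$ are disjoint. Pushing up near $A$ and down near $B$ therefore gives an inverse up to isotopy. ∎

A bifibration $\mathcal E\to\mathrm{Mfld}$ *has base change* if $b_!a^*\to v^*u_!$ is invertible for every Mayer–Vietoris square. If $F$ satisfies cobase change, then $\mathcal U(F-,Y)$ classifies such a bifibration.

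In particular, for $z\in\mathrm{Mfld}$ the functor $\mathrm{Bord}^\circ(j-,z)$ classifies a bifibration with base change, which we denote $\mathcal E^z$. Its objects are the open bordisms ending at $z$, and its cartesian arrows are the restrictions $W|_M\to W$. Its cocartesian arrows over $M\subseteq N$ come from the unit above. They are the inclusions
$$(M\times I)\cup_MW\ \subseteq\ \big(N\times[0,1)\cup M\times\{1\}\big)\cup_MW. \tag{1}$$

We will also use the following description of adjoints in functor 2-categories.

**Proposition 2.6** ([Hau21, AGH24]; see [Neu25, §2.1]).

1. *A natural transformation of 2-functors has a right adjoint if and only if its components do and the Beck–Chevalley 2-morphisms of its naturality squares are invertible. The dual statement holds for left adjoints.*
2. *A morphism of the lax arrow 2-category $\mathrm{Fun}^{\mathrm{lax}}(\Delta^1,\mathcal U)$ has a right adjoint if and only if it is strong (that is, a commuting square) and both of its components have right adjoints. The right adjoint is the mate. Dually, right adjoints in $\mathrm{Fun}^{\mathrm{oplax}}(\Delta^1,\mathcal U)$ are strong.*
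3. *In both arrow 2-categories, invertibility of 2-morphisms is detected on components, and the strong morphisms form the locally full sub-2-category $\mathrm{Fun}(\Delta^1,\mathcal U)$.*

## 3 Step domains

In this section we consider bordisms that come with a presentation as a zigzag. Any bifibration with base change can be evaluated on such a presentation. Our goal is to show that the result is invariant under isotopy equivalences.

### 3.1 Zigzags

A *Riemann domain* is an $n$-manifold without boundary, equipped with a local diffeomorphism to $\mathbb R^n$. Let $\mathcal R$ be the ordinary category of finitary Riemann domains and embeddings over $\mathbb R^n$. Pulling back the standard framing gives a functor $\mathcal R\to\mathrm{Mfld}$.

A *slab domain* is a bordism with a local diffeomorphism to $\mathbb R^n\times I$ that takes $\partial_i$ to $\mathbb R^n\times\{i\}$. Its *slices*, the level sets of $t$, are Riemann domains.

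**Definition 3.1.** A slab domain is a *step domain* if its slices are finitary and there is a finite set $T=\{1=t_0>\dots>t_k=0\}$ such that over each interval $(t_i,t_{i-1})$ it is a product $d_i\times(t_i,t_{i-1})$. We say that it is *adapted* to $T$.

Let $c_i$ be the slice at $t_i$. Moving points vertically gives a zigzag in $\mathcal R$,
$$c_0\to d_1\leftarrow c_1\to\dots\to d_k\leftarrow c_k .$$
This is an equivalence between step domains adapted to $T$, with embeddings over $\mathbb R^n\times I$, and zigzags of this shape, with natural transformations. As a bordism from $c_k$ to $c_0$, a step domain is a composite of morphisms $j(f)$ and $j(f)^R$. In particular it is finitary and open.

Fix $z\in\mathcal R$. Let $\mathrm{St}^z$ be the ordinary category of step domains with $c_0=z$, and embeddings over $\mathbb R^n\times I$ that fix $z$. Taking $c_k$ defines a cartesian fibration $\mathrm{St}^z\to\mathcal R$. Forgetting the immersion and keeping the framing defines a functor
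$$\rho\colon\mathrm{St}^z\to\mathcal E^z$$
over $\mathrm{Mfld}$.

Let $X_m$ be the category of zigzags $z\to\cdot\leftarrow\cdots$ with $m$ arrows, mapping to $\mathcal R$ by the last entry. Then $X_0=\{z\}$. Moreover $X_{m+1}$ is the free cocartesian fibration on $X_m$ if $m$ is even, and the free cartesian fibration if $m$ is odd. The inclusion $X_m\to X_{m+1}$ appends an identity.

For the rest of the section, fix a bifibration with base change $\mathcal E\to\mathrm{Mfld}$.

**Definition 3.2.** A functor $X_m\to\mathcal E$ over $\mathrm{Mfld}$ is *standard* if, for $1\le l\le m$, its restriction to $X_l$ preserves cocartesian arrows when $l$ is odd and cartesian arrows when $l$ is even. A functor $\mathrm{St}^z\to\mathcal E$ over $\mathrm{Mfld}$ is *standard* if it is standard on each subcategory $\mathrm{St}^z_T\simeq X_{2k}$ of step domains adapted to some $T$.

So a standard functor starts from an object of $\mathcal E_z$, and alternately pushes it forward and pulls it back along the zigzag.

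**Lemma 3.3.** *Evaluation on $z\times I$ is an equivalence from the space of standard functors $\mathrm{St}^z\to\mathcal E$ to $\mathcal E_z^\simeq$. The functor $\rho$ is standard.*

*Proof.* By the universal property of free fibrations [GHN17, Theorem 4.5], restriction from $X_{m+1}$ to $X_m$ is an equivalence on spaces of standard functors. So each of these spaces is $\mathcal E_z^\simeq$.

Adding a point to $T$ replaces an entry $d_i$ by $d_i\leftarrow d_i\to d_i$. The resulting functor $X_{2k}\to X_{2k+2}$ is obtained from the inclusion $X_{2i-1}\to X_{2i+1}$ by repeatedly applying the two free constructions. Restriction along it therefore preserves standard functors. Since $\mathrm{St}^z$ is the filtered union of the $\mathrm{St}^z_T$, the space in question is the limit of a constant diagram over a contractible poset.

A zigzag padded with identities is a step domain that begins with a cylinder. A cartesian arrow of $X_{2i}$ changes the width $c_i$ of this cylinder and keeps $d_i$. Up to the unit constraint, this is a restriction of the incoming boundary. A cocartesian arrow of $X_{2i-1}$ enlarges $d_i$ and keeps $c_{i-1}$. Its source and target both receive arrows of the form (1) from the case $d_i=c_{i-1}$, so it is cocartesian in $\mathcal E^z$. ∎

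### 3.2 Elementary moves

Fix a standard functor $\Phi\colon\mathrm{St}^z\to\mathcal E$ and an object $Y\in\mathrm{St}^z$ with $\partial_0Y=x$. We need to evaluate $\Phi$ on open subsets of $Y$ that do not contain the whole boundary.

For an open subset $V\subseteq Y$ that is a step domain, squeeze $V$ into $\mathbb R^n\times[\frac13,\frac23]$ and attach $x\times[0,\frac13)$ and $z\times(\frac23,1]$. Let $\Psi(V)\in\mathcal E_x$ be the value of $\Phi$ on the result, that is, on the zigzag
$$z\to z\leftarrow c_0\to\dots\leftarrow c_k\to x\leftarrow x .$$
This is functorial in $V$. It agrees with $\Phi$ on those $V$ that contain $\partial Y$.

**Lemma 3.4.** *Let $V\subseteq V'$ be step domains in $Y$, adapted to the same $T$. Then $\Psi(V)\to\Psi(V')$ is invertible in each of the following cases:*

- **(a)** *The inclusion is an isotopy equivalence on every slice.*
- **(b)** *The two zigzags differ only in two adjacent entries, $c\to d$ and $c'\to d'$, and these form a Mayer–Vietoris square with $d'=d\cup c'$ and $c=d\cap c'$.*

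*Proof.* Case (a) holds because isotopy equivalences are invertible in $\mathrm{Mfld}$.

In case (b), name the maps $a\colon c\to d$, $b\colon c\to c'$, $u\colon d\to d'$ and $v\colon c'\to d'$. Suppose the zigzag passes through $d$ before $c$, and arrives at $d$ with the object $e\in\mathcal E_d$. Then the other zigzag arrives at $d'$ with $u_!e$. The comparison map is the pushforward of $b_!a^*e\to v^*u_!e$ to the next entry, transported along the rest of the zigzag. This is invertible by base change.

If the zigzag passes through $c$ first, the comparison map is obtained in the same way from $a_!b^*\to u^*v_!$, which is also invertible. ∎

A *box* in a slab domain is an open subset mapped diffeomorphically onto a product of relatively open intervals in $\mathbb R^n\times I$.

**Definition 3.5.** Let $V\subseteq V'$ be step domains in a slab domain. The inclusion is an *elementary move* if there are a box $Q$ and a coordinate direction $w=\pm e_i$ such that:

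1. $V'\setminus V$ is contained in a compact subset of $Q$,
2. $V\cap Q$ and $V'\cap Q$ are both closed under moving in the direction $w$ within $Q$, and
3. if $w$ is vertical, then $Q$ does not meet the boundary.

**Lemma 3.6.** *Elementary moves are isotopy equivalences. Those taking place in $Y$ are inverted by $\Psi$.*

*Proof.* Choose a compact sub-box $L\subseteq Q$ containing $V'\setminus V$, and a function $\lambda\ge0$ with compact support in $Q$ that is positive on $L$. The forward flow of $\lambda w$ preserves $V$ and $V'$. After a fixed time every point of $L$ has left $L$, so the flow carries $V'$ into $V$. This proves the first claim.

If $w$ is horizontal, the flow preserves each slice, and Lemma 3.4(a) applies.

Suppose that $w$ points up. Choose $T$ adapted to $V$ and $V'$ and containing the two end times of $Q$. Put $V_i=V\cup(V'\cap\{t>t_i\})$, so that $V_0=V$ and $V_k=V'$. The inclusion $V_{i-1}\subseteq V_i$ changes only the entries $c_{i-1}$ and $d_i$. If it changes anything, then $[t_i,t_{i-1}]$ lies within the time interval of $Q$.

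Inside $Q$, the maps $c_{i-1}\to d_i$ and $c'_{i-1}\to d'_i$ are then bijective, by condition 2. Outside $Q$, we have $c_{i-1}=c'_{i-1}$ and $d_i=d'_i$. Hence the four entries form a Mayer–Vietoris square, and Lemma 3.4(b) applies. If $w$ points down, use $V\cup(V'\cap\{t<t_i\})$ instead. ∎

We now approximate arbitrary open sets by step domains. Let $W$ be a relatively compact open subset of a slab domain, and let $\delta$ be a negative power of $2$. Consider the closed cubes of the grid of mesh $\delta$ in $\mathbb R^n\times I$. Let $W^\delta$ be the interior of the union of all their lifts that lie in $W$. There are finitely many such lifts, so $W^\delta$ has compact closure in $W$. As $\delta\to0$, the sets $W^\delta$ increase and exhaust $W$.

Each $W^\delta$ is a step domain. To see that its slices are finitary, note that a slice is a finite union of sheets over open boxes $\prod(a_i,b_i)$. On each sheet take the function $\prod\big((x_i-a_i)(b_i-x_i)\big)^3$, extend it by zero, and add these up. The sum is positive and $C^2$, with compact superlevel sets. It is semialgebraic on each sheet, so it has finitely many critical values. A superlevel set at a small level is therefore a core, after smoothing.

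**Lemma 3.7.** *Let $K=\{g\ge0\}$ be a compact region in a slab domain.*

1. *Let $g'\le g''$ be smooth functions that are sufficiently close to $g$ in the uniform $C^1$ norm. For all small $\delta$, the inclusion $\{g'>0\}^\delta\subseteq\{g''>0\}^\delta$ is a composite of elementary moves.*
2. *For all small $\delta$, the inclusion $\mathring K^\delta\subseteq\mathring K$ is an isotopy equivalence.*

*Proof.* Cover $\{g=0\}$ by boxes $Q_1,\dots,Q_m$ with coordinate directions $w_l$, such that the derivative of $g$ along $w_l$ is bounded below by a positive constant on a slightly larger box. For boxes meeting the boundary we can take $w_l$ horizontal, since $0$ is a regular value of the restriction of $g$ to the boundary.

Choose functions $\psi_l\ge0$ with compact support in $Q_l$, whose sum is at most $1$ and equals $1$ near $\{g=0\}$. Put
$$g_l=g'+(g''-g')(\psi_1+\dots+\psi_l).$$
These functions increase with $l$ and are $C^1$-close to $g$. In particular they increase along $w_l$ on the enlarged box. We have $g_0=g'$ and $\{g_m>0\}=\{g''>0\}$.

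For small $\delta$, the sets $\{g_{l-1}>0\}^\delta$ and $\{g_l>0\}^\delta$ differ only near the support of $\psi_l$. If a point of $Q_l$ moves in the direction $w_l$, then every grid cube containing its new position is a forward translate of a grid cube containing its old one. So both sets satisfy condition 2 of Definition 3.5. This proves (1).

For (2), take a small $\epsilon>0$. For small $\delta$ we have
$$\{g>\epsilon\}^\delta\subseteq\{g>\epsilon\}\subseteq\{g>0\}^\delta\subseteq\{g>0\}.$$
The first two inclusions compose to an isotopy equivalence by (1). The last two compose to the addition of a collar. The claim follows by the two-out-of-six property. ∎

### 3.3 Isotopy invariance

**Proposition 3.8.** *A standard functor $\Phi\colon\mathrm{St}^z\to\mathcal E$ inverts every isotopy equivalence in a fiber of $\mathrm{St}^z\to\mathcal R$.*

*Proof.* Let $U\subseteq Y$ be such an isotopy equivalence, and define $\Psi$ as above. For any open $W\subseteq Y$, put
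$$\hat\Psi(W)=\operatorname*{colim}_V\Psi(V)\in\mathrm{Ind}(\mathcal E_x),$$
where $V$ runs over the step domains with compact closure in $W$. This poset is directed, and $\hat\Psi$ preserves directed unions. If $W$ is relatively compact, the $W^\delta$ are cofinal. So Lemmas 3.6 and 3.7 show that $\hat\Psi$ inverts the inclusions $\{g'>0\}\subseteq\{g''>0\}$ of Lemma 3.7.

*Step 1: if $W$ is a step domain, then $\hat\Psi(W)\simeq\Psi(W)$.* For small $\eta$, let $W_\eta\subseteq W$ have slice $c_i$ when $|t-t_i|\le\eta$, and agree with $W$ elsewhere. The inclusion $W_\eta\subseteq W$ is a composite of inclusions of type (b), with degenerate squares.

Now replace each $c_i$ and $d_i$ by the interior of a core, choosing the core of $c_i$ inside the interiors of the cores of its neighbours. This gives an inclusion $V\subseteq W_\eta$ of type (a). These $V$ have compact closure in $W$ and are cofinal, which proves the claim.

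*Step 2: if $K_s$ is an isotopy of compact regions in $W$, then the invertibility of $\hat\Psi(\mathring K_s)\to\hat\Psi(W)$ does not depend on $s$.* Write $K_s=\{g_s\ge0\}$, fix $s_0$, and take $\epsilon>0$ small. For $s$ near $s_0$ we have $g_{s_0}-\epsilon\le g_s$, and both functions are close to $g_{s_0}$. So $\hat\Psi$ inverts $\{g_{s_0}>\epsilon\}\subseteq\mathring K_s$. The condition is therefore locally constant in $s$.

*Step 3: if $K$ is a core of $W$, then $\hat\Psi(\mathring K)\to\hat\Psi(W)$ is invertible.* The set $W$ is a directed union of interiors of cores containing $K$. So we may assume that $W=\{g>0\}$ is the interior of a compact region.

For small $\epsilon$, the functor $\hat\Psi$ inverts $\{g>\epsilon\}\subseteq W$. Since $K$ is a core, the region $\{g\ge\epsilon\}$ is isotopic in $W$ to a region $K'\subseteq\mathring K$. By Step 2, the composite
$$\hat\Psi(\mathring K')\to\hat\Psi(\mathring K)\to\hat\Psi(W)$$
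is invertible. Hence the second map has a section. But $K'$ is a core of $\mathring K$, so the same argument gives a section of the first map. It follows that both maps are invertible.

Finally, a core of $U$ is also a core of $Y$. Steps 1 and 3 now show that $\Psi(U)\to\Psi(Y)$ is invertible. ∎

## 4 The universal property of bordisms

In this section we show that inverting the isotopy equivalences of step domains recovers all open framed bordisms, with their spaces of embeddings. We then combine this with Section 3 to prove Theorem A.

### 4.1 Localization

We need a variant of the Seifert–van Kampen theorem.

**Lemma 4.1.** *Let $(E_a\to X)_a$ be a diagram of local homeomorphisms to a space $X$, indexed by an ordinary category. Suppose that for every $\phi\in X$, the category of pairs $(a,e)$ with $e\in E_a$ over $\phi$ is weakly contractible. Then $\operatorname{hocolim}_aE_a\to X$ is a weak equivalence.*

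*Proof.* When the $E_a$ are open subsets of $X$, this is [HA, Theorem A.3.1]. In general, consider the category of triples $(a,O,s)$, where $O\subseteq X$ is open and $s$ is a section of $E_a$ over $O$. Applying the special case to each $E_a$ identifies the homotopy colimit of the sets $O$ with $\operatorname{hocolim}_aE_a$.

For $\phi\in X$, the triples with $\phi\in O$ form a cocartesian fibration over the category of pairs $(a,e)$, with cofiltered fibers. So they form a weakly contractible category. The special case applied to $X$ now identifies the same homotopy colimit with $X$. ∎

**Proposition 4.2.** *The following functors are localizations at the isotopy equivalences:*

1. *$\mathcal R\to\mathrm{Mfld}$;*
2. *the functor $\rho\colon\mathrm{St}^z_x\to\mathrm{Bord}^\circ(x,z)$ on the fiber over any $x\in\mathcal R$.*

*Proof.* We prove (2). Let $\mathcal Z_k$ be the category of chains $U_0\to\dots\to U_k$ in $\mathrm{St}^z_x$ and levelwise isotopy equivalences. A localization is the category associated to the simplicial space of the classifying spaces $|\mathcal Z_k|$ [MG19, Theorem 3.8]. So it suffices to show that
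$$|\mathcal Z_k|\to\mathrm{Map}([k],\mathrm{Bord}^\circ(x,z))$$
has contractible fibers. The fiber over a chain $W_0\subseteq\dots\subseteq W_k$ is the colimit, over $U_\bullet\in\mathcal Z_k$, of the space of equivalences $W_\bullet\simeq U_\bullet$.

Choose cores $K_i\subseteq W_i$ with $K_i\subseteq\mathring K_{i+1}$, and put $K=K_k$. Fix collars of $x$ and $z$ in $W_k$. We use three spaces:

- $\mathrm{Fr}$ is the space of framings of $K$ that agree with the given one along $x$ and $z$.
- $X$ is the space of immersions $K\to\mathbb R^n\times I$ that agree to first order with the given ones along $x$ and $z$, and send all other points into $\mathbb R^n\times(0,1)$.
- $E(U_\bullet)$ is the space of embeddings $K\to U_k$ that agree to first order with the inclusion along $x$ and $z$, and carry each $K_i$ onto a core of $U_i$.

By isotopy extension, the space of equivalences $W_\bullet\simeq U_\bullet$ is the homotopy fiber of the composite $E(U_\bullet)\to X\to\mathrm{Fr}$ over the given framing.

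Since $W_k$ is open, every component of $K$ has nonempty free boundary. The relative h-principle for equidimensional immersions of open manifolds ([Phi67], [EM02, §7.2]) therefore says that $X\to\mathrm{Fr}$ is a weak equivalence. It remains to show that $\operatorname{hocolim}E(U_\bullet)\to X$ is a weak equivalence.

Each map $E(U_\bullet)\to X$ is a local homeomorphism, because a small perturbation of an immersion of the compact set $K$ lifts uniquely to a small perturbation of a given lift. We check the hypothesis of Lemma 4.1 at $\phi\in X$. Every component of $U_i$ meets the image of $K_i$. So by uniqueness of lifts, the category of pairs $(U_\bullet,e)$ over $\phi$ is a preorder. We show that every finite set of its objects, including the empty set, has a lower bound.

Attach a collar to the free boundary of $K$ and extend $\phi$ over it. This gives a slab domain containing $K$, with boundary inside $x\sqcup z$. In it, let $K_i^+$ be nested enlargements of the $K_i$ by thin collars. If the collars are thin enough, each of the given embeddings $e'\colon K\to U'_k$ extends to $K_k^+$ and takes $K_i^+$ into $U_i'$.

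Put $V_i=(\mathring K_i^+)^\delta$. For small $\delta$, the region $K_i$ is a core of $V_i$ by Lemma 3.7(2). In particular $\partial_0V_i\subseteq x$ and $\partial_1V_i\subseteq z$ are isotopy equivalences. Let $U_i$ be obtained from $V_i$ by replacing its slices over $[0,\delta)$ with $x$, and its slices over $(1-\delta,1]$ with $z$. Then $U_i\in\mathrm{St}^z_x$. The inclusion $V_i\subseteq U_i$ is an isotopy equivalence on slices, so $K_i$ is a core of $U_i$.

For small $\delta$, each of the given $U_i'$ contains $x\times[0,\delta]$ and $z\times[1-\delta,1]$. So $V_i\to U_i'$ extends to an embedding $U_i\to U_i'$. It is an isotopy equivalence, because $K_i$ is a core of both. This is the required lower bound.

The proof of (1) is the same with no boundary. There $K$ is a compact $n$-manifold, $X$ is its space of immersions into $\mathbb R^n$, and the lower bounds are the $\mathring K_i^+$ themselves. ∎

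### 4.2 The universal property

By a *map of bifibrations* we mean a functor over the base that preserves cartesian and cocartesian arrows.

**Proposition 4.3.** *Let $z\in\mathrm{Mfld}$, and let $\mathcal E$ be a bifibration with base change. Evaluation on $\mathrm{id}_z$ is an equivalence from the space of maps of bifibrations $\mathcal E^z\to\mathcal E$ to $\mathcal E_z^\simeq$.*

*Proof.* By Proposition 4.2(1), we may assume $z\in\mathcal R$. We may also pull both bifibrations back to $\mathcal R$. Indeed, restriction along a localization is fully faithful on natural transformations, and preservation of cocartesian arrows can be tested over $\mathcal R$.

Now $\rho\colon\mathrm{St}^z\to\mathcal E^z|_{\mathcal R}$ is a map of cartesian fibrations and a localization on each fiber. Hence it is the localization at the fiberwise isotopy equivalences [Hin16, Proposition 2.1.4]. By Proposition 3.8, every standard functor factors uniquely as $G\rho$.

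By Lemma 3.3, it remains to see that $G$ is a map of bifibrations if and only if $G\rho$ is standard. One direction holds because $\rho$ is standard. For the other, every object of $\mathcal E^z|_{\mathcal R}$ is the image of a zigzag in some $X_{2k}$. The cartesian arrows into it come from $X_{2k}$, and the cocartesian arrows out of it come from $X_{2k+1}$. If $G\rho$ is standard, then $G$ preserves both kinds. ∎

**Theorem 4.4.** *For every 2-category $\mathcal U$, restriction along $j$ identifies $\mathrm{Map}(\mathrm{Bord}^\circ,\mathcal U)$ with the subspace of $\mathrm{Map}(\mathrm{Mfld},\mathcal U)$ of functors satisfying cobase change. If $\mathcal U$ is symmetric monoidal, the same holds with $\mathrm{Map}^\otimes$ in place of $\mathrm{Map}$.*

*Proof.* There is a universal functor $i\colon\mathrm{Mfld}\to\mathcal X$ satisfying cobase change. To construct it, attach a copy of the walking adjunction along each morphism, which adds only a property [RV16], and invert the Beck–Chevalley 2-morphisms. The functor $i$ is essentially surjective. By Lemma 2.5 we get an essentially surjective functor $\mathcal X\to\mathrm{Bord}^\circ$.

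Apply the universal property of $\mathcal X$ to the opposites of $\mathrm{Cat}$ and of $\mathrm{Fun}(\Delta^1,\mathrm{Cat})$, and use Proposition 2.6(1). This shows that functors $\mathcal X^{\mathrm{op}}\to\mathrm{Cat}$ are the same as bifibrations with base change, and that their natural transformations are the maps of bifibrations. By the Yoneda lemma, $\mathcal X(i-,z)$ has the universal property of Proposition 4.3. So $\mathcal X(i-,z)\to\mathrm{Bord}^\circ(j-,z)$ is an equivalence for all $z$, and therefore $\mathcal X\simeq\mathrm{Bord}^\circ$.

Let $S$ be a finite set. An object of $\mathrm{Mfld}^S$ is a manifold with a locally constant map to $S$. All our arguments apply unchanged to manifolds labelled in this way, so $j^S$ has the same universal property.

A symmetric monoidal functor is a natural transformation of diagrams indexed by finite pointed sets. Hence
$$\mathrm{Map}^\otimes(\mathrm{Bord}^\circ,\mathcal U)\simeq\lim_{S_+\to T_+}\mathrm{Map}\big((\mathrm{Bord}^\circ)^S,\mathcal U^T\big),$$
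with the limit taken over the twisted arrow category. This is the space of those $F\in\mathrm{Map}^\otimes(\mathrm{Mfld},\mathcal U)$ for which every composite $\mathrm{Mfld}^S\to\mathrm{Mfld}^T\to\mathcal U^T$ satisfies cobase change. The first functor in the composite preserves Mayer–Vietoris squares. So the condition holds exactly when $F$ satisfies cobase change. ∎

## 5 Rigid algebras and handlebodies

We now relate cobase change to rigidity. We first do so in 2-categories with enough colimits, where factorization homology exists. We then remove this assumption by restricting to handlebodies.

### 5.1 Linear 2-categories

**Definition 5.1.** A *linear 2-category* is a symmetric monoidal category $\mathcal U$ with small colimits, preserved by $\otimes$ in each variable, together with a symmetric monoidal colimit-preserving functor $\mathrm{Pr}^L\to\mathcal U$. We require that the resulting action admit hom-objects $\mathcal U(X,Y)\in\mathrm{Pr}^L$. These make $\mathcal U$ a symmetric monoidal 2-category.

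In a linear 2-category, composition and tensor product preserve colimits in the hom-categories. Moreover $\mathcal U(-,Y)$ takes colimits to limits of categories.

For a small symmetric monoidal $\mathrm{Pr}^L$-enriched category $\mathcal A$, let $P(\mathcal A)$ be the enriched presheaves with Day convolution. The Yoneda embedding $\mathcal A\to P(\mathcal A)$ is fully faithful, and it is the universal enriched symmetric monoidal functor from $\mathcal A$ to a linear 2-category [Hin23].

Given a small symmetric monoidal 2-category $\mathcal U$, we take presheaves on each hom-category and then apply $P$. This gives a locally fully faithful symmetric monoidal functor $\mathcal U\to\widehat{\mathcal U}$ to a linear 2-category, naturally in $\mathcal U$. When $\mathcal U$ is large, we enlarge the universe.

The next lemma is well known for presentable categories; compare [Ram26, §1.1].

**Lemma 5.2.** *Let $X=\operatorname{colim}_aX_a$ be a colimit in a linear 2-category, whose transition maps are left adjoints. Then:*

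1. *The maps $\iota_a\colon X_a\to X$ are left adjoints.*
2. *The map $\operatorname{colim}_a\iota_a\iota_a^R\to\mathrm{id}_X$ is invertible.*
3. *A map $f$ out of $X$ is a left adjoint if every $f\iota_a$ is.*

*Proof.* For any morphism $g$, postcomposition with $g$ has a right adjoint $g^!$ on each hom-category. By the Yoneda lemma and Proposition 2.6(1), a morphism $f$ is a left adjoint if and only if precomposition with $f$ preserves limits and commutes with every $g^!$.

The transition functors of the limit $\mathcal U(X,Y)\simeq\lim_a\mathcal U(X_a,Y)$ have these two properties. So limits and the functors $g^!$ are computed componentwise on $\mathcal U(X,Y)$. This gives (1) and (3).

The equivalence $\mathcal U(X,X)\to\lim_a\mathcal U(X_a,X)$ has left adjoint $(e_a)\mapsto\operatorname{colim}_ae_a\iota_a^R$. The counit at $\mathrm{id}_X$ is the map in (2). ∎

We call a left adjoint $\iota\colon X'\to X$ *dominant* if $\mathrm{id}_X$ is an iterated colimit of morphisms of the form $\iota h\iota^R$. Precomposition with $\iota$ and postcomposition with $\iota^R$ are then conservative.

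The following lemma holds in any symmetric monoidal 2-category. For presentable stable categories it is due to [GR17]. The argument below is the one given for commutative algebras in [Ram26, §1.2], where it is attributed to Neuhauser.

**Lemma 5.3.** *Let $B$ be a rigid algebra. A map of left $B$-modules that has a right adjoint in $\mathcal U$ has one in left $B$-modules.*

*Proof.* The algebra $B$ is self-dual, with evaluation $\mathrm{ev}=\eta^R\mu$ and coevaluation $\mathrm{coev}=\mu^R\eta$ [Neu25, §3]. Let $X$ be a left $B$-module with action $a$. The 2-functor $-\otimes_BX$ is always defined on free right modules. Applying it to $\mu\dashv\mu^R$ shows that $a$ has the right adjoint $a^R=(B\otimes a)(\mathrm{coev}\otimes X)$. By the duality,
$$a\simeq(\mathrm{ev}\otimes X)(B\otimes a^R).$$

The right adjoint of a module map is a lax module map [Neu25, §2.3]. In other words, it is a module over the rigid algebra $\mathrm{id}_B$ in $\mathrm{Fun}^{\mathrm{oplax}}(\Delta^1,\mathcal U)$. Apply the previous paragraph in that 2-category. The morphism $a^R$ is strong by Proposition 2.6(2), and $\mathrm{ev}$ is strong because it is constant. So $a$ is strong, which is the claim. ∎

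### 5.2 Factorization homology

**Lemma 5.4.** *If a symmetric monoidal functor $F\colon\mathrm{Mfld}\to\mathcal U$ satisfies cobase change, then $A=F(\mathbb R^n)$ is a rigid $\mathbb E_n$-algebra.*

*Proof.* The unit and multiplication are left adjoints. By the projection formula [Neu25, §2.3], it remains to check the Beck–Chevalley condition for the square comparing $\mu\otimes\mu\colon A^{\otimes4}\to A^{\otimes2}$ and $A\otimes\mu\otimes A\colon A^{\otimes4}\to A^{\otimes3}$ over $A$.

Take three parallel hyperplanes in $\mathbb R^n$. Let $U$ be the complement of the middle one and $V$ the complement of the outer two. The square in question is the image of the Mayer–Vietoris square of $\mathbb R^n=U\cup V$. ∎

Let $\mathcal U$ be linear, and let $A$ be a symmetric monoidal functor to $\mathcal U$ from $\mathrm{Disk}$, or from its $(n+1)$-framed variant. Its *factorization homology* is the left Kan extension
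$$F(M)=\int_MA=\operatorname*{colim}_{D\to M}A(D).$$
It is defined on all $n$-manifolds with the corresponding kind of framing, and the indexing category does not depend on the framing.

By [AF15], $F$ is the unique symmetric monoidal extension of $A$ that is a left Kan extension. It satisfies excision:
$$F(M_-\cup_{N\times\mathbb R}M_+)\simeq F(M_-)\otimes_{F(N\times\mathbb R)}F(M_+).$$
For manifolds that are not finitary, this follows from the finitary case by exhaustion.

**Proposition 5.5.** *If the $\mathbb E_n$-algebra underlying $A$ is rigid, then $F=\int A$ satisfies cobase change. Moreover, if an open subset $U$ meets every component of $M$, then $F(U)\to F(M)$ is dominant.*

*Proof.* Up to isotopy and equivalences, every embedding of discs is built from units and multiplications. So $A$ sends it to a left adjoint. By Lemma 5.2, $F$ sends every embedding to a left adjoint. If $U$ meets every component of $M$, then every $D\to M$ factors through $U$ up to isotopy. Dominance follows from Lemma 5.2(2).

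Let $M=U\cup V$. The closed sets $M\setminus U$ and $M\setminus V$ are disjoint, so they are separated by a hypersurface $N$ with a collar $N\times\mathbb R\subseteq U\cap V$. Write $M=M_-\cup_{N\times\mathbb R}M_+$, with $M\setminus V\subseteq M_-$ and $M\setminus U\subseteq M_+$. Put $V_-=V\cap M_-$, $U_+=U\cap M_+$ and $B=F(N\times\mathbb R)$. By excision, the image of the Mayer–Vietoris square is obtained by tensoring over $B$ the two module maps
$$F(V_-)\to F(M_-),\qquad f\colon F(U_+)\to F(M_+).$$

We claim that $f$ has a right adjoint in left $B$-modules. By the projection formula, we must show that a certain 2-morphism between maps out of $B\otimes F(M_+)$ is invertible. This can be tested after restricting to $F(D)\otimes F(M_+)$, for all discs $D\to N\times\mathbb R$.

Each such $D$ factors up to isotopy through $N_0\times\mathbb R$, where $N_0\subseteq N$ is a finite disjoint union of discs. The algebra $B_0=F(N_0\times\mathbb R)$ is a finite tensor product of copies of the underlying algebra of $A$ and of its opposite. So it is rigid. The restriction of our 2-morphism to $B_0\otimes F(M_+)$ is the corresponding 2-morphism for $B_0$, which is invertible by Lemma 5.3. This proves the claim.

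We finish as in [Neu25, §5.1]. By the claim and Proposition 2.6(1), $f$ induces left adjoints between bar complexes in $\mathrm{Fun}(\Delta^{\mathrm{op}},\mathcal U)$. In each simplicial degree, the two directions of the square act on different tensor factors. So the Beck–Chevalley 2-morphism of the square of bar complexes is invertible. Geometric realization is a 2-functor, and therefore preserves this property. ∎

We call a functor $Z$ on $\mathrm{Bord}$ or $\mathrm{Bord}^\circ$ *excisive* if $\operatorname{colim}_{D\to M}Z(D)\to Z(M)$ is invertible for every object $M$.

**Corollary 5.6.** *For a linear 2-category $\mathcal U$, evaluation on $\mathbb R^n$ is an equivalence from the space of excisive symmetric monoidal functors $\mathrm{Bord}^\circ\to\mathcal U$ to $\mathrm{Alg}^{\mathrm{rig}}_{\mathbb E_n}(\mathcal U)^\simeq$.*

*Proof.* Combine Theorem 4.4, Lemma 5.4 and Proposition 5.5. ∎

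We write $Z_A$ for the functor corresponding to $A$.

### 5.3 The universal rigid algebra

A *1-handlebody* is a manifold obtained from finitely many $(n+1)$-balls by gluing along disjoint boundary discs.

**Definition 5.7.** The locally full sub-2-category $\mathrm{Hbdy}\subseteq\mathrm{Bord}^\circ$ has the objects of $\mathrm{Disk}$. Its morphisms are the bordisms $W$ with a core that is a 1-handlebody meeting $\partial W$ in discs.

This is a symmetric monoidal sub-2-category, and it contains $j(f)$ and $j(f)^R$ for every $f$ in $\mathrm{Disk}$. By Lemmas 2.5 and 5.4, $\mathbb R^n$ is a rigid $\mathbb E_n$-algebra in $\mathrm{Hbdy}$.

**Lemma 5.8.** *Every morphism of $\mathrm{Hbdy}$ is a composite of morphisms $j(f)$ and $j(f)^R$ with $f$ in $\mathrm{Disk}$.*

*Proof.* The class of such composites is closed under disjoint union. It contains the permutations, and the evaluation and coevaluation of $\mathbb R^n$. So it is closed under exchanging incoming and outgoing discs, and under gluing two boundary discs. It therefore suffices to treat a ball with $k$ incoming discs and no outgoing ones.

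After permuting the discs, this ball is isomorphic, as an oriented bordism, to the $k$-fold multiplication followed by $\eta^R$. The two framings differ by a twist in $\pi_1SO(n+1)$ along a collar of each disc.

If $n\ge2$, the map $\pi_1SO(n)\to\pi_1SO(n+1)$ is surjective, so the twist is undone by a diffeomorphism that rotates the collar. If $n=1$, the twist is produced by inserting curls into the collar. A curl of either sign is a composite of a coevaluation, a permutation and an evaluation. ∎

**Theorem 5.9.** *For every symmetric monoidal 2-category $\mathcal U$, evaluation on $\mathbb R^n$ is an equivalence*
$$r\colon\mathrm{Map}^\otimes(\mathrm{Hbdy},\mathcal U)\xrightarrow{\ \sim\ }\mathrm{Alg}^{\mathrm{rig}}_{\mathbb E_n}(\mathcal U)^\simeq .$$

*Proof.* We first construct a section. Let $A$ be a rigid $\mathbb E_n$-algebra in $\mathcal U$. Corollary 5.6 gives $Z_A\colon\mathrm{Bord}^\circ\to\widehat{\mathcal U}$. Let $\mathcal H$ be the full image of
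$$\mathrm{Disk}\to\mathrm{Hbdy}\times_{\widehat{\mathcal U}}\mathcal U .$$
The projection $\mathcal H\to\mathrm{Hbdy}$ is essentially surjective and locally fully faithful. Since $A$ is rigid in $\mathcal U$, the morphisms $j(f)^R$ lift to $\mathcal H$. By Lemma 5.8 all morphisms lift, so the projection is an equivalence.

We obtain a symmetric monoidal functor $s(A)\colon\mathrm{Hbdy}\to\mathcal U$ extending $A$. The functors $\widehat{\mathcal U}\to\widehat{\mathcal U'}$ preserve colimits, and hence factorization homology. So $s$ is natural in $\mathcal U$, and $rs\simeq\mathrm{id}$.

By the Yoneda lemma, $sr$ is precomposition with the endofunctor $e=s(\mathbb R^n)$ of $\mathrm{Hbdy}$. It remains to show that $e$ is an equivalence. It commutes with the functor from $\mathrm{Disk}$, so by Lemma 5.8 it is surjective on objects and on morphisms. We show that it is locally fully faithful.

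Put $\mathcal W=\widehat{\mathrm{Bord}^\circ}$, with its locally fully faithful functor $y\colon\mathrm{Bord}^\circ\to\mathcal W$. Let $A=y(\mathbb R^n)$. By naturality of $s$, we have $ye\simeq Z_A|_{\mathrm{Hbdy}}$. So it suffices to show that $Z_A$ and $y$ agree on $\mathrm{Hbdy}$.

The universal property of left Kan extension gives a natural transformation $\int A\to yj$ of functors on $\mathrm{Mfld}$, which is invertible on discs. Regard it as a functor
$$\mathrm{Mfld}\to\mathrm{Fun}^{\mathrm{lax}}(\Delta^1,\mathcal W).$$
Its source and target satisfy cobase change, and it sends all morphisms to strong squares. By Proposition 2.6, it satisfies cobase change itself. Theorem 4.4 extends it to a functor on $\mathrm{Bord}^\circ$, whose source and target are $Z_A$ and $y$ by uniqueness.

This extension sends discs to invertible arrows. For $f$ in $\mathrm{Disk}$, it sends $j(f)$ to a strong square between invertible arrows. It sends $j(f)^R$ to the mate of that square, which is again strong. By Lemma 5.8, the restriction to $\mathrm{Hbdy}$ lands among the invertible arrows of $\mathrm{Fun}(\Delta^1,\mathcal W)$. It is thus an equivalence $Z_A|_{\mathrm{Hbdy}}\simeq y|_{\mathrm{Hbdy}}$. ∎

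**Remark 5.10.** Allowing all $(n+1)$-framed discs as objects does not change $\mathrm{Hbdy}$ up to equivalence. So $O(n+1)$ acts on $\mathrm{Hbdy}$ by change of framing, and hence on the space of rigid $\mathbb E_n$-algebras in any $\mathcal U$.

## 6 Closed manifolds

A closed manifold does not immerse in Euclidean space of its own dimension, so Section 4 does not apply to it. In this section we recover closed manifolds from their punctured versions. Throughout, $\mathcal U$ is a linear 2-category.

### 6.1 Descent

Let $G$ be a functor from $\mathrm{Bord}(x,y)$ or $\mathrm{Bord}^\circ(x,y)$ to a cocomplete category. Given a bordism $W$, a subset $P$ of its interior and a finite set $S_0$ of interior points, consider the map
$$\operatorname*{colim}_{S}\,G\big(W\setminus(S_0\cup S)\big)\to G(W\setminus S_0). \tag{2}$$
Here $S$ runs over the nonempty finite subsets of $P$, ordered by reverse inclusion.

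**Definition 6.1.** The functor $G$ *satisfies descent* if (2) is invertible whenever $P$ is a smoothly embedded compact arc and $S_0=\emptyset$. A 2-functor to $\mathcal U$ satisfies descent if it does so on each hom-category.

**Lemma 6.2.** *If $G$ satisfies descent, then (2) is invertible for every $S_0$ and every $P$ that contains an arc.*

*Proof.* Suppose first that $P$ contains a point $p$ of $S_0$. The diagram is unchanged by $S\mapsto S\cup\{p\}$. This map is a right adjoint, hence cofinal, onto a poset with terminal object $\{p\}$. So (2) is invertible, for any $G$. Together with descent for $W\setminus S_0$, this proves the lemma when $P$ is an arc.

In general, choose an arc $P'\subseteq P$, and consider the colimit of $G(W\setminus(S_0\cup S\cup S'))$ over $S\subseteq P$ and $S'\subseteq P'$. Taking the colimit over $S'$ first gives the source of (2). Taking the colimit over $S$ first gives its target, by the previous paragraph. ∎

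**Lemma 6.3.** *Let $x$ and $y$ be open. Restriction from $\mathrm{Bord}(x,y)$ to $\mathrm{Bord}^\circ(x,y)$ is an equivalence on categories of functors satisfying descent.*

*Proof.* Let $C_1,\dots,C_m$ be the compact components of $W$, which are closed manifolds. A core of an open bordism $V$ has free boundary in each component. So an embedding of this core into $W$ misses a point of each $C_i$. By Lemma 4.1,
$$\operatorname*{colim}_{S_1,\dots,S_m}\mathrm{Map}\Big(V,\,W\setminus\big(S_0\cup\textstyle\bigcup_iS_i\big)\Big)\simeq\mathrm{Map}(V,W\setminus S_0)$$
for every finite $S_0$, where $S_i$ runs over the nonempty finite subsets of $C_i$.

Hence the left Kan extension of a functor $G$ on $\mathrm{Bord}^\circ(x,y)$ takes $W\setminus S_0$ to $\operatorname{colim}G(W\setminus(S_0\cup\bigcup_iS_i))$. By Lemma 6.2, a functor on $\mathrm{Bord}(x,y)$ that satisfies descent is left Kan extended from open bordisms. Conversely, interchanging colimits shows that the left Kan extension of a functor satisfying descent again satisfies descent. ∎

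**Lemma 6.4.** *An excisive functor $Z$ on $\mathrm{Bord}$ or $\mathrm{Bord}^\circ$ satisfies descent.*

*Proof.* Let $M$ be an object and $P\subseteq M$ an arc. Every finite configuration in $M$ misses some point of $P$. Lemma 4.1, applied to configuration spaces, gives $\operatorname{colim}_S\mathrm{Map}(D,M\setminus S)\simeq\mathrm{Map}(D,M)$ for every union of discs $D$. So $Z(M)\simeq\operatorname{colim}_SZ(M\setminus S)$. By Lemma 5.2(2),
$$\operatorname*{colim}_S\,Z(\iota_S\iota_S^R)\simeq\mathrm{id}_{Z(M)},\qquad\text{where }\iota_S=j(M\setminus S\to M).$$

The diagram $S\mapsto\iota_S\iota_S^R$ is obtained by restricting $M\times I$ to $M\setminus S$ and pushing forward again. By (1), it is the diagram $S\mapsto(M\times I)\setminus(S\times\{\frac12\})$. So descent holds for $M\times I$ along $P\times\{\frac12\}$. Composition preserves colimits, so it also holds for any bordism $W'\circ(M\times I)\circ W''$ along this arc.

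Any two arcs in the same component of a bordism $W$ are ambient isotopic. It is therefore enough to write $W$, up to equivalence, in the above form with $M$ meeting a given component. In $\mathrm{Bord}^\circ$, we replace $W$ by a step domain using Proposition 4.2, and let $M$ be a slice. In $\mathrm{Bord}$, we let $M$ be the disjoint union of $\partial_0W$ and the boundary of a small ball. ∎

### 6.2 The classification

**Proposition 6.5.** *Restriction from $\mathrm{Bord}$ to $\mathrm{Bord}^\circ$ is an equivalence on spaces of symmetric monoidal functors to $\mathcal U$ that satisfy descent.*

*Proof.* Replace each hom-category of $\mathrm{Bord}$ by its category of presheaves, localized so that the cones in Definition 6.1 become colimits. Gluing and disjoint union preserve these cones. So we obtain a symmetric monoidal $\mathrm{Pr}^L$-enriched category $L\mathrm{Bord}$. Its enriched symmetric monoidal functors to $\mathcal U$ are the symmetric monoidal functors $\mathrm{Bord}\to\mathcal U$ satisfying descent.

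Define $L\mathrm{Bord}^\circ$ in the same way. By Lemma 6.3, the functor $L\mathrm{Bord}^\circ\to L\mathrm{Bord}$ is fully faithful. By the universal property of $P$, it suffices to show that
$$P(L\mathrm{Bord}^\circ)\to P(L\mathrm{Bord})$$
is an equivalence. This functor is fully faithful, so we need only show that its right adjoint, restriction of presheaves, is conservative.

Given an object $M$, let $U\subseteq M$ be the complement of one point in each component, and put $\iota=j(U\to M)$. Apply descent to $M\times I$, once in each component. It shows that in $L\mathrm{Bord}$ the identity of $M$ is an iterated colimit of morphisms $\iota_S\iota_S^R$ with $S$ meeting every component. Each such $\iota_S$ factors through $\iota$ up to isotopy, so $\iota$ is dominant.

For a presheaf $G$, the functor $G(\iota)\colon G(M)\to G(U)$ is therefore conservative. It preserves colimits and has the left adjoint $G(\iota^R)$. By the Barr–Beck theorem [HA, §4.7.3], it is monadic, with monad $G(\iota^R\iota)$. A map of presheaves commutes with these adjunctions. So if it is invertible at the open object $U$, then it is invertible at $M$. ∎

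**Theorem 6.6.** *For a linear 2-category $\mathcal U$, evaluation on $\mathbb R^n$ is an equivalence from the space of excisive symmetric monoidal functors $\mathrm{Bord}\to\mathcal U$ to $\mathrm{Alg}^{\mathrm{rig}}_{\mathbb E_n}(\mathcal U)^\simeq$.*

*Proof.* By Corollary 5.6, Lemma 6.4 and Proposition 6.5, only one point remains. Let $Z\colon\mathrm{Bord}\to\mathcal U$ be symmetric monoidal, satisfy descent, and be excisive on open manifolds. We must show that $Z$ is excisive.

Let $F$ be the factorization homology of the restriction of $Zj$ to $(n+1)$-framed discs, and let $F\to Zj$ be the comparison map. It is invertible on open manifolds, and both functors are symmetric monoidal. So it suffices to treat $q\colon F(M)\to Z(M)$ for $M$ closed and connected. By Lemma 5.2(3), $q$ is a left adjoint.

Let $U$ and $V$ be the complements of two distinct points of $M$, and write $\iota_U\colon F(U)\to F(M)$ and $\iota_V\colon F(V)\to F(M)$. The functor $F$ satisfies cobase change by Proposition 5.5, and $Zj$ does by Lemma 2.5. They agree on $U$, $V$ and $U\cap V$. Comparing their Beck–Chevalley isomorphisms shows that the unit of $q\dashv q^R$ induces an isomorphism
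$$\iota_V^R\iota_U\xrightarrow{\ \sim\ }\iota_V^Rq^Rq\,\iota_U .$$
The maps $\iota_U$ and $\iota_V$ are dominant by Proposition 5.5, so the unit is invertible.

It follows that the counit of $q\dashv q^R$ is invertible after precomposition with $q\iota_U$. By descent, $q\iota_U$ is dominant, as in the proof of Proposition 6.5. So the counit is invertible too, and $q$ is an equivalence. ∎

**Remark 6.7.** An isotopy equivalence between compact bordisms is a diffeomorphism. So the closed objects, compact bordisms and invertible 2-morphisms of $\mathrm{Bord}$ form the usual framed cobordism category. Restricting $Z_A$ to it gives the field theory mentioned in the introduction.
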